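# Deterministic $O(\sqrt{\log n})$-Approximation for Sparsest Cut and Balanced Cut in Close-to-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chuzhoy (SODA 2023) gave deterministic almost-linear time algorithms that approximate Sparsest Cut and Lowest Conductance Cut within $O(\log^7 n\log\log n)$, and Minimum Balanced Cut within $(\log n)^{8+o(1)}$. We reduce all three factors to $O(\sqrt{\log n}\,\log\log n)$ in deterministic time $m^{1+o(1)}$, and to $O(\sqrt{\log n})$ in deterministic time $m^{1+\epsilon}$ for every fixed $\epsilon>0$. The latter matches the best factor known in polynomial time, even with randomization. We also reduce the loss in deterministic expander decomposition from $(\log n)^{9+o(1)}$ to $(\log n)^{1.5+o(1)}$. The main tool is a deterministic substitute for the power method with a random starting vector. It gives a Cut Player that certifies constant expansion, which we then use inside a variant of the Distanced Matching Game.

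## 1. Introduction

Sparse cuts underlie divide-and-conquer algorithms on graphs and expander decompositions. Many of their uses, notably in dynamic algorithms, need these cuts to be found both quickly and deterministically.

Our input graphs are undirected and unweighted, with $n$ vertices and $m$ edges. The *sparsity* of a cut $(A,B)$ is $|E(A,B)|/\min\{|A|,|B|\}$. Its *conductance* has volumes (sums of degrees) in place of cardinalities. Sparsest Cut and Lowest Conductance Cut ask to minimize these ratios. Minimum Balanced Cut asks for a smallest cut with at least a third of the volume on each side. A *bicriteria* approximation may replace a third by a smaller constant.

The best polynomial-time factor known for these problems is $O(\sqrt{\log n})$ [ARV09]. With randomization it can be reached quickly: Sherman [She09] obtains $O(\sqrt{\log n/\epsilon})$ from $\tilde O(n^\epsilon)$ maximum flows (see also [KS26]).

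Deterministic algorithms have lagged behind. The algorithm of [CGL+20] has factor $(\log n)^{O(1/\epsilon^2)}$ in time $m^{1+\epsilon+o(1)}$. Chuzhoy [Chu23] reached polylogarithmic factors in time $m^{1+o(1)}$. These are the best stated bounds we know of, and they remain in use [LV26]. Later constant-approximation tools for multicommodity flow and distances [HHL+24, HLS24] offer a route to better factors, by embedding a prescribed expander as in [Chu23, CKPS23]. That route is subject to the $\Omega(\log n)$ flow-cut gap [LR99]. Our results go below this barrier.

### 1.1 Algorithmic Tools

**A deterministic spectral test.** The fast randomized algorithms apply a power of a matrix to a random vector. We give a deterministic procedure that plays this role for sparse matrices. It either finds a bounded vector that the matrix shrinks only moderately, or certifies that the matrix has small norm outside a few coordinates. It rests on a new algorithm for additive matrix sparsification. The deterministic Laplacian sparsifiers of Li and Vaughn [LV26] are sparser than ours, but their running time has an $n^2$ term.

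**The Cut Player.** In the version of the Cut-Matching Game [KRV09] used in [CGL+20, Chu23], the Cut Player must find a balanced sparse cut or a large induced expander. For bounded degree and fixed $\epsilon$, the player of [Chu23] certifies expansion $\Omega(1/\log^2 n)$ in time $n^{1+O(\epsilon)}$. Ours certifies expansion $\Omega(1)$.

### 1.2 Applications to Cut Problems

All bounds in this table are deterministic.

| Problem | [Chu23] | Here, time $m^{1+o(1)}$ | Here, time $m^{1+\epsilon}$ |
|---|---|---|---|
| Sparsest Cut, Lowest Conductance Cut | $O(\log^7n\log\log n)$ | $O(\sqrt{\log n}\log\log n)$ | $O_\epsilon(\sqrt{\log n})$ |
| Minimum Balanced Cut (bicriteria) | $(\log n)^{8+o(1)}$ | $O(\sqrt{\log n}\log\log n)$ | $O_\epsilon(\sqrt{\log n})$ |
| Loss in expander decomposition | $(\log n)^{9+o(1)}$ | $O(\log^{1.5}n\log\log n)$ | $O_\epsilon(\log^{1.5}n)$ |

Our dependence on $\epsilon$ is $2^{O(1/\epsilon^3)}$, which is far worse than in Sherman's randomized algorithm. We have not optimized constants.

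**Organization.** Section 2 states the results and outlines the proofs, and Section 3 collects preliminaries. Sections 4–6 develop sparsification, the spectral test and the Cut Player. Section 7 proves the main theorem, and Section 8 derives the bounds in the table.

## 2. Overview of Our Results and Techniques

Throughout, $1/\epsilon$ is an integer exceeding a large absolute constant, and
$$p=2^{c^*/\epsilon}$$
for a large integer constant $c^*$. An integer $n$ is *large* if $\log n\ge 2^{C/\epsilon^3}$. The absolute constant $C$ is chosen after $c^*$, and is taken bigger in each theorem than in the theorems it uses. Thus each power $n^{\alpha}$ with $\alpha\ge2^{-O(1/\epsilon^3)}$ that we meet dominates $\mathrm{poly}\log n$ and $2^{O(1/\epsilon^3)}$.

### 2.1 Sparsification and the Spectral Test

A *line* of a matrix is a row or a column. A matrix is *$\Delta$-bounded* if each line has at most $\Delta$ nonzero entries, whose absolute values sum to at most 1.

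An *$r$-list* is a multiset of triples $(u,v,a)$, with $u,v\in[n]$ and $a\in[-1,1]$, that has at most $r$ triples in each row $u$ and in each column $v$. Its matrix is $\frac1r\sum a\,e_ue_v^{\top}$, which is $r$-bounded. For $n\times n$ matrices we write $\eta=n^{-10/p}$.

**Theorem 2.1.** *Let $A$ be a symmetric $\Delta$-bounded $n\times n$ matrix, with $n$ large. In time $\Delta n^{1+O(\epsilon)}$, a deterministic algorithm computes an $r$-list with $r\le 2n^{2\epsilon}$, whose matrix $A'$ is symmetric and satisfies $\|A-A'\|\le\eta$. Its triples occur only at nonzero positions of $A$.*

We repeatedly halve the list according to a signing of small norm. To bound the norm, we square the matrix several times, multiplying only entries whose indices share one more digit each time. The last matrix is diagonal, so scalar derandomization suffices. The digit-by-digit pairing is in the style of [BKW03]. Short closed walks were used for sparsification, in a different way, in [CGP+18].

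**Theorem 2.2.** *There is a power of two $\alpha=2^{-O(1/\epsilon^3)}<\epsilon$ with the following property. Given $A$ as in Theorem 2.1, a deterministic algorithm computes in time $\Delta n^{1+O(\epsilon)}$:*

- *either a vector $z\in[-1,1]^n$ with $\|Az\|_1\ge n^{1-9/p}$;*
- *or a set $U\subseteq[n]$ with $|U|\le n^{1-1/p}$, such that $\|Ax\|\le n^{-\alpha}\|x\|$ for every $x$ vanishing on $U$.*

The algorithm alternates powering, restriction to diagonal blocks, and sparsification. A recursion over blocks also appears in [CGL+20], where every level loses a polylogarithmic factor. Here a level loses a factor in the exponent $\alpha$ that depends only on $\epsilon$.

### 2.2 A Cut Player with Constant Expansion

From now on, $\varphi=\alpha/4$.

**Theorem 2.3.** *Let $H$ be a multigraph of maximum degree at most 10 on $N$ vertices, with $N$ large. In time $N^{1+O(\epsilon)+o(1)}$, a deterministic algorithm computes:*

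- *either a cut with at most $p^{-1/3}N$ edges and at least $N/20$ vertices on each side;*
- *or a set of at least $9N/10$ vertices that induces a $\varphi$-expander.*

### 2.3 Balanced Cut, Sparsest Cut and Expander Decomposition

Given positive integer vertex weights $\pi$, a graph is a *$(\psi,\pi)$-expander* if every cut $(S,S')$ has at least $\psi\min\{\pi(S),\pi(S')\}$ edges. When $\pi\equiv1$ it is a *$\psi$-expander*. The following is our main theorem.

**Theorem 2.4.** *Let $G=(V,E)$ have positive integer vertex weights $\pi$. Assume that $k=\pi(V)$ is large, $|E|\le k$, and $\pi(v)\le k/2$ for all $v$. Given $\psi>0$, a deterministic algorithm computes in time $k^{1+O(\epsilon)+o(1)}$ a partition $(A,B)$ of $V$, with $B$ possibly empty, such that $\pi(A)\ge k/3$ and*
$$|E(A,B)|\le\Gamma\psi\,\pi(B),\qquad\text{where }\ \Gamma=2^{O(1/\epsilon^3)}\sqrt{\log k}.$$
*Moreover, either $\pi(B)\ge k/3$, or $G[A]$ is a $(\psi,\pi)$-expander.*

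As in [ARV09, AHK10, She09], expansion is certified by an expander flow. Multiplicative weights reduce its construction to building an expander out of pairs that are close under given edge lengths.

For that task we adapt Chuzhoy's Distanced Matching Game. The Distancing Player boosts Theorem 2.3, in the manner of [FS97], to obtain labels of $\epsilon\log k$ bits that vary slowly along the current edges. The Matching Player connects many pairs with very different labels by short paths, or else finds a sparse cut. The labels are short enough that all directions in the rounding of [ARV09] can be enumerated.

**Theorem 2.5.** *For large $n$, there are deterministic algorithms with running time $m^{1+O(\epsilon)+o(1)}$ that compute:*

1. *$2^{O(1/\epsilon^3)}\sqrt{\log n}$-approximate solutions to Sparsest Cut and Lowest Conductance Cut;*
2. *a cut with at least a quarter of the volume on each side, of size at most $2^{O(1/\epsilon^3)}\sqrt{\log n}$ times the optimum of Minimum Balanced Cut;*
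3. *for any $0<\delta<1$, a vertex partition that cuts at most $\delta m$ edges, each of whose parts induces a graph of conductance at least $\delta/(2^{O(1/\epsilon^3)}\log^{1.5}n)$.*

The last column of the table follows by rescaling $\epsilon$. For the preceding column, take $1/\epsilon=\lfloor c(\log\log\log n)^{1/3}\rfloor$ with a small constant $c$.

## 3. Preliminaries

Logarithms are binary. We write $\partial S$ for the set of edges leaving $S$. The notation $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_1$ is the sum of the absolute values of all entries. The matrix $J$ is the projection onto constant vectors. Real numbers are kept to $\mathrm{poly}\log n$ bits; all our estimates tolerate the resulting errors.

We use two standard matrix facts. If the absolute row sums of $M$ are at most $a$ and its absolute column sums are at most $b$, then $\|M\|\le\sqrt{ab}$. If $M$ is symmetric and $\|x\|=1$, then Jensen's inequality gives
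$$\|Mx\|^t\le\|M^tx\|\qquad(t=1,2,\dots).\tag{1}$$

### 3.1 Known Results

**(F1)** [CGL+20, Theorem 2.4]. There is a constant $0<c_0\le1$ such that, for every $r>1$, an $r$-vertex $c_0$-expander of maximum degree at most 9 can be built deterministically in time $O(r)$.

Now add loops, apply Cheeger's inequality and take a power. For $\zeta<1/2$, this gives a symmetric nonnegative integer $r\times r$ matrix $X$ with line sums $D=\zeta^{-O(1)}$ and $\|X/D-J\|\le\zeta$.

**(F2)** With polynomially bounded integer data, an exact minimum-cost flow can be computed deterministically in time $m^{1+o(1)}$ [BCK+23]. The same holds for single-source shortest paths with negative lengths and no negative cycles [HJS25].

**(F3)** [BHHT25], sharpening [HHT23]. Let $q\ge2$. Suppose that the edges of a $k$-vertex graph are partitioned into matchings $M_1,M_2,\dots$, and that the ends of each edge of $M_i$ are at distance greater than $q$ in $M_1\cup\dots\cup M_{i-1}$. Then the graph has $O(qk^{1+2/q})$ edges.

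### 3.2 Powering

The next lemma is the derandomized squaring of Rozenman and Vadhan [RV05], applied to signed entries.

**Lemma 3.1.** *Given an $r$-list with symmetric matrix $A$, and $\zeta<1/2$, one can compute an $r'$-list with $r'=r(p/\zeta)^{O(\log p)}$, whose matrix $B$ satisfies $\|B-A^p\|\le\zeta$. The running time is $\tilde O(nr')$, and any block-diagonal structure of the list is preserved.*

*Proof.* Take $X,D$ from (F1) with error $\zeta/p$. Let the triples of row $u$ be $(u,v_i,a_i)$, padded with zeros to length $r$. For all $u,i,j$, create $X_{ij}$ copies of $(v_i,v_j,a_ia_j)$, omitting the padding. The result is an $rD$-list with a symmetric matrix $B'$.

For a vector $x$, put $y_u=(a_ix_{v_i})_i$. Then
$$|x^\top(B'-A^2)x|=\frac1r\Big|\sum_u y_u^\top(X/D-J)y_u\Big|\le\frac{\zeta}{p}\|x\|^2 .$$
Repeat this step $\log p$ times. Each step at most doubles the previous error and adds $\zeta/p$. ∎

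### 3.3 Trimming

The following is a one-shot form of the trimming step of [SW19].

**Lemma 3.2.** *Let $\mu\le\pi$ be vertex weights, with $\mu$ possibly negative. Suppose that $|\partial S|\ge\psi\mu(S)$ whenever $\pi(S)\le\pi(V)/2$. One minimum cut computation finds a set $Z$ such that $\pi(Z)\le2(\pi(V)-\mu(V))$ and $G-Z$ is a $(\psi/4,\pi)$-expander. If $\mu\ge0$, then also $|\partial Z|\le\psi\pi(Z)/2$.*

*Proof.* Let $Z$ minimize $f(Z)=\frac2\psi|\partial Z|+2\mu(Z)-\pi(Z)$. The bounds on $\pi(Z)$ and $|\partial Z|$ follow from $f(Z)\le f(\emptyset)=0$.

Let $(S,S')$ be a cut of $G-Z$ with $\pi(S)\le\pi(S')$. By assumption, $2\mu(S)\le\frac2\psi(|E(S,S')|+|E(S,Z)|)$. Therefore
$$0\le f(Z\cup S)-f(Z)=\tfrac2\psi\big(|E(S,S')|-|E(S,Z)|\big)+2\mu(S)-\pi(S)\le\tfrac4\psi|E(S,S')|-\pi(S).\qquad∎$$

## 4. Deterministic Sparsification – Proof of Theorem 2.1

The key step is the following lemma.

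**Lemma 4.1.** *Given an $r$-list with $n^{2\epsilon}\le r\le n^3$, one can choose deterministically, in time $rn^{1+O(\epsilon)}$, a sign $\sigma_e$ for each triple $e=(u,v,a)$ so that:*

- *the list of triples $(u,v,\sigma_ea)$ has a matrix of norm at most $\eta^2$; and*
- *the signs in each line sum to at most $\eta^2r$ in absolute value.*

We first deduce the theorem. Let $1/w$ be the smallest power of 2 that is at least $\Delta n^{2\epsilon}$. Replace each entry $A_{uv}$ by $\lfloor|A_{uv}|/w\rfloor$ triples $(u,v,\operatorname{sign}A_{uv})$, each of weight $w$. The matrix $M=w\sum a\,e_ue_v^\top$ satisfies $\|A-M\|\le n^{-2\epsilon}$, and every line has weight at most 1.

As long as all lines have weight at most 2, the triples form a $(2/w)$-list. While $2/w\ge n^{2\epsilon}$, apply Lemma 4.1, discard the triples with $\sigma_e=-1$, and double $w$. A round changes $M$ by at most $2\eta^2$ in norm, and changes each line weight by at most $2\eta^2$. Over the $O(\log n)$ rounds, these changes total at most $\nu=O(\eta^2\log n)$. In particular, line weights stay below 2.

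At the end, $2n^{-2\epsilon}<w\le4n^{-2\epsilon}$. The triples form an $r$-list for $r=\lceil(1+\nu)/w\rceil\le n^{2\epsilon}$. Its matrix $M/(rw)$ is within $\nu+w$ of $M$, hence within $\eta$ of $A$. Adding the transposed triples gives the required $2r$-list.

### 4.1 Proof of Lemma 4.1

Let $K=\lceil n^\epsilon\rceil$, $L=1/\epsilon$ and $s=\lfloor n^{\epsilon^2}\rfloor$, so that $r\ge Ks^24^L$. Write every index with $L$ digits in base $K$.

**Step 1: Symbolic lists.** We treat the signs as variables. For $j=0,\dots,L$ we construct an $rs^j$-list, with matrix $A_j(\sigma)$, that has the following properties.

- **(I1)** Each coefficient is a number in $[-1,1]$ times a product of $2^j$ distinct variables.
- **(I2)** Each variable occurs in at most $(2s)^j$ triples.
- **(I3)** The two indices of each triple agree in their first $j$ digits.

List 0 consists of the triples $(u,v,\sigma_ea)$. Given list $j$, divide each row into $K$ classes according to digit $j+1$ of the column index.

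While a class has at least $s(4s)^j$ unused triples, extract from it a *group* of $s$ triples with pairwise disjoint sets of variables. A greedy choice succeeds, since a triple shares variables with at most $(4s)^j$ triples, itself included.

For each ordered pair of distinct triples $(u,v,a),(u,v',a')$ in a group, put $(v,v',aa')$ into list $j+1$. A triple is the first member of fewer than $s$ pairs, and the second member of fewer than $s$ pairs. Hence we obtain an $rs^{j+1}$-list that satisfies (I1)–(I3).

**Claim 4.2.** *For every $\sigma$, $\ \|A_j\|\le s^{-1/2}+(\|A_{j+1}\|+1/s)^{1/2}$.*

*Proof.* The ungrouped triples contribute a matrix with absolute row sums at most $Ks4^j/r\le1/s$ and absolute column sums at most 1. Its norm is at most $s^{-1/2}$.

Let $B$ be the contribution of the grouped triples. A row contains at most $rs^{j-1}$ groups, so Cauchy–Schwarz gives
$$\|Bx\|^2\le\frac1{rs^{j+1}}\sum_{\text{groups }P}\Big(\sum_{(u,v,a)\in P}ax_v\Big)^2\le\frac{\|x\|^2}{s}+x^\top A_{j+1}x.\qquad∎$$

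The numbers $b_j=\max\{\|A_j\|,1/s\}$ thus satisfy $b_j\le3\sqrt{b_{j+1}}$. If $\|A_L\|\le1/s$, then $\|A_0\|\le9s^{-2^{-L}}\le\eta^2$, because $c^*$ is large.

**Step 2: Choosing the signs.** By (I3), $A_L$ is diagonal. Consider $3n$ polynomials $P_i(\sigma)$: the diagonal entries of $A_L$, and the sums of the signs in the lines of the input, divided by $r$. It suffices to make all of them at most $1/s$ in absolute value.

Each $P_i$ is multilinear without constant term, and its terms have total absolute coefficient at most 1. By (I2), the terms that contain any one variable have total absolute coefficient at most $\omega=2^L/r$.

We use the hyperbolic cosine method [Spe77]. Order the variables and write $P_i=\sum_e\sigma_eg_{i,e}$, where $\sigma_eg_{i,e}$ collects the terms whose last variable is $\sigma_e$. Let $\omega_{i,e}\le\omega$ be their total absolute coefficient. Then $g_{i,e}$ depends only on earlier signs, and $|g_{i,e}|\le\omega_{i,e}$. After $t$ signs are fixed, define
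$$\Phi_t=\sum_i\cosh\Big(\omega^{-1/2}\sum_{e\le t}\sigma_eg_{i,e}\Big)\exp\Big(\tfrac12\sum_{e>t}\omega_{i,e}\Big).$$

Averaging over the next sign $\sigma_e$ multiplies the $i$th hyperbolic cosine by $\cosh(\omega^{-1/2}g_{i,e})\le\exp(\omega_{i,e}/2)$. So one of the two choices does not increase $\Phi$, and we take it. Since $\Phi_0\le3n\sqrt e$, we end with $|P_i|\le\sqrt\omega\,(\ln(6n)+1)\le1/s$ for all $i$.

Each list has at most $nrs^L$ triples, and forming a group takes time $n^{O(\epsilon)}$. Choosing a sign involves only the terms that contain it. The running time follows. ∎

## 5. The Spectral Test – Proof of Theorem 2.2

In this section $K=\lceil n^{\epsilon^2}\rceil$ and $L=1/\epsilon^2$, so $n\le K^L\le2n$. Indices are again written with $L$ digits in base $K$.

### 5.1 Constructing the Hierarchy

We build lists with symmetric matrices $A_0,\dots,A_L$, where $A_j$ joins only indices that agree in their first $j$ digits. The matrix $A_0$ is obtained from $A$ by Theorem 2.1.

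Given $A_j$, use Lemma 3.1 to compute $B_j$ with $\|B_j-A_j^p\|\le K^{-2}$. This matrix is $n^{O(\epsilon)}$-bounded, since $\log p=O(1/\epsilon)$. Let $b_{u,i}$ be row $u$ of $B_j$, restricted to the columns whose digit $j+1$ equals $i$. Define
$$C_j=\sum_{u,i}\frac{b_{u,i}b_{u,i}^\top}{\|b_{u,i}\|_1+1/K}.$$
The absolute sum of row $v$ of $C_j$ is at most that of column $v$ of $B_j$, so $C_j$ is also $n^{O(\epsilon)}$-bounded. We obtain $A_{j+1}$ from $C_j$ by Theorem 2.1.

For fixed $u$, the denominators sum to at most 2. Cauchy–Schwarz and the triangle inequality give, respectively,
$$\|B_jx\|^2\le2x^\top C_jx,\qquad\|C_jx\|_1\le\sum_{u,i}|\langle b_{u,i},x\rangle|.\tag{2}$$

The matrix $A_L$ is diagonal. Let $U=\{v:|A_L(v,v)|>n^{-1/p}\}$.

### 5.2 Case 1: $|U|\le n^{1-1/p}$

Let $x$ be a unit vector vanishing on $U$. Then $\|A_Lx\|\le n^{-1/p}$. Suppose that $\|A_{j+1}x\|\le n^{-b}$, where $b=(4p)^{j+1-L}/p$. By (1) and (2),
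$$\|A_jx\|^p\le\|B_jx\|+K^{-2}\le\sqrt{2(n^{-b}+\eta)}+K^{-2}\le3n^{-b/2}\le n^{-b/4}.$$
By induction, $\|A_0x\|\le n^{-2\alpha}$ for $\alpha=(4p)^{-L}/(2p)=2^{-O(1/\epsilon^3)}$. Hence $\|Ax\|\le n^{-2\alpha}+\eta\le n^{-\alpha}$, and we return $U$.

### 5.3 Case 2: $|U|>n^{1-1/p}$

Now the all-ones vector $z$ satisfies $\|A_Lz\|_1\ge n^{1-2/p}$. The next lemma carries such a vector back by one level.

**Lemma 5.1.** *Let $z\in[-1,1]^n$ satisfy $\|A_{j+1}z\|_1\ge\rho n$, where $\rho\ge n^{-8/p}$. In time $n^{1+O(\epsilon)}$ one can find $z'\in[-1,1]^n$ with $\|A_jz'\|_1\ge K^{-5/p}\rho n$.*

Over $L$ applications, $\rho$ stays at least $n^{-2/p}(2n)^{-5/p}\ge n^{-8/p}$. The last vector satisfies $\|Az\|_1\ge(n^{-8/p}-\eta)n\ge n^{1-9/p}$, and we return it. It remains to prove the lemma.

*Proof.* **Step 1: A vector-valued witness.** Let $Y_0$ be the $n\times K$ matrix whose row $v$ has $z_v$ in the column given by digit $j+1$ of $v$, and zeros elsewhere. By (2), $\|B_jY_0\|_1\ge\|C_jz\|_1\ge(\rho-\eta)n$. Also, $\|(B_j-A_j^p)Y_0\|_1\le\sqrt{nK}\,K^{-2}\sqrt n$. Thus
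$$\|A_j^pY_0\|_1\ge(\rho-\eta-K^{-3/2})n.$$

Let $\tau=K^{-2/p}$. For $t=0,\dots,p-1$, write $A_jY_t=Y_{t+1}+R_t$. Here $R_t$ consists of the rows of Euclidean norm greater than $\tau^{t+1}$, and $Y_{t+1}$ consists of the other rows. Since $A_j$ has absolute row sums at most 1, every row of every $Y_t$ and $R_t$ has $\ell_1$-norm at most 1. We have
$$A_j^pY_0=Y_p+\sum_tA_j^{p-1-t}R_t,\qquad\|Y_p\|_1\le n\sqrt K\,\tau^p=nK^{-3/2}.$$

Multiplication by $A_j$ does not increase $\|\cdot\|_1$, so $\sum_t\|R_t\|_1\ge\rho n/2$. Some $R_t$ therefore has at least $\rho n/(2p)$ nonzero rows. For this $t$, the matrix $Z=Y_t/\tau^t$ has rows of Euclidean norm at most 1, and
$$\|A_jZ\|_F^2\ge\tau^2\rho n/(2p).$$

**Step 2: Rounding.** For $\sigma\in\{\pm1\}^K$, let
$$F(\sigma)=\|A_jZ\sigma\|^2-\frac1n\sum_v\cosh\big((Z\sigma)_v\big).$$
For uniform $\sigma$, we have $\mathbb EF\ge\|A_jZ\|_F^2-\sqrt e\ge\frac12\|A_jZ\|_F^2$. Given $A_jZ$, each conditional expectation of $F$ can be computed with $O(nK)$ operations. So we can find $\sigma$ with $F(\sigma)\ge\frac12\|A_jZ\|_F^2$.

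Since $F(\sigma)>0$ and $\|A_jZ\sigma\|^2\le nK\le n^2$, every entry of $Z\sigma$ is at most $\ln(2n^3)$ in absolute value. Put $z'=Z\sigma/\ln(2n^3)$. The entries of $A_jz'$ lie in $[-1,1]$, so
$$\|A_jz'\|_1\ge\|A_jz'\|^2\ge\frac{K^{-4/p}\rho n}{4p\ln^2(2n^3)}\ge K^{-5/p}\rho n.\qquad∎$$

## 6. An Algorithm for the Cut Player – Proof of Theorem 2.3

We maintain a vertex set $X$, initially $V(H)$, and iterate while $n=|X|\ge19N/20$. Within an iteration, cuts refer to $H[X]$.

Let $W=I-\mathcal L/20$, where $\mathcal L$ is the Laplacian of $H[X]$. Then $W$ is doubly stochastic and $0\preceq W\preceq I$. Let $t=\lceil\epsilon\log n\rceil$, and let $\tilde J$ be the normalized matrix from (F1) with $\|\tilde J-J\|\le n^{-\epsilon}$. We apply Theorem 2.2 to the $n^{O(\epsilon)}$-bounded matrix $(W^t-\tilde J)/2$.

**Case 1: a vector $z$ is returned.** Put $y_0=z-Jz$. Then $\|y_0\|^2\le n$ and $\|W^ty_0\|^2\ge n^{1-18/p}$. So for some $i<t$, the vector $y=W^iy_0$ satisfies
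$$\|Wy\|^2\ge n^{-18/(pt)}\|y\|^2\ge\Big(1-\frac{18}{\epsilon p}\Big)\|y\|^2 .$$
It follows that
$$\sum_{uv\in E(H[X])}(y_u-y_v)^2=20\,y^\top(I-W)y\le\frac{360}{\epsilon p}\|y\|^2.$$

We now round as in Cheeger's inequality. Subtract a median from $y$ to obtain $y'$, and let $f_v=y'_v|y'_v|\in[-4,4]$. Since $y$ has mean zero, $\|f\|_1\ge\|y\|^2\ge n^{1-18/p}$. By Cauchy–Schwarz and the degree bound, $\sum_{uv}|f_u-f_v|\le O((\epsilon p)^{-1/2})\|f\|_1$.

Integrate over the threshold cuts of $f$. The number of cut edges integrates to $\sum_{uv}|f_u-f_v|$, and the size of the smaller side integrates to $\|f\|_1$. Thresholds whose smaller side has fewer than $\|f\|_1/16$ vertices account for at most half of the second integral. Hence some threshold cut has at least $n^{1-18/p}/16$ vertices on each side, and sparsity $O((\epsilon p)^{-1/2})\le p^{-1/3}$. We delete its smaller side from $X$.

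This case occurs $O(N^{18/p})\le N^{O(\epsilon)}$ times. If $|X|$ falls below $19N/20$, then $|X|\ge19N/40$ still holds, and at most $p^{-1/3}N$ edges leave $X$. We then return the cut defined by $X$.

**Case 2: a set $U$ is returned.** Let $S\subseteq X\setminus U$ with $|S|\le n/2$, and put $x=\mathbf 1_S-J\mathbf 1_S$. Then $\|x\|^2\ge|S|/2$, and
$$\|W^tx\|=\|(W^t-J)\mathbf 1_S\|\le3n^{-\alpha}\sqrt{|S|}\le n^{-\alpha/2}\|x\|.$$
By (1) and $t\le\log n$, we get $\|Wx\|\le2^{-\alpha/2}\|x\|\le(1-\alpha/4)\|x\|$. So $|\partial S|=20\,x^\top(I-W)x\ge\alpha|S|$.

For an arbitrary $S\subseteq X$ with $|S|\le n/2$, it follows that $|\partial S|\ge\alpha|S\setminus U|-10|S\cap U|$. Apply Lemma 3.2 with $\pi\equiv1$ and $\psi=\alpha$, where $\mu$ equals $-10/\alpha$ on $U$ and 1 elsewhere. It removes at most $2(1+10/\alpha)|U|\le N/20$ vertices and leaves a $\varphi$-expander, which we return. ∎

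## 7. Balanced Cut via Distanced Matchings – Proof of Theorem 2.4

The theorem follows from the next lemma.

**Lemma 7.1.** *Let $k=\pi(V)$ be large, let $|E|\le2k$, and let $1\le\kappa\le k^3$ be an integer. In time $k^{1+O(\epsilon)+o(1)}$, a deterministic algorithm finds:*

- *either a cut with $O(k\sqrt{\log k}/\kappa)$ edges and weight at least $k/10^4$ on each side, which we call a good cut;*
- *or a set $Z$ with $\pi(Z)\le k/2$ and $|\partial Z|\le\pi(Z)/\kappa$, such that $G-Z$ is a $(\varphi/(4\kappa),\pi)$-expander.*

*Proof of Theorem 2.4.* We may assume that $\psi\ge k^{-2}$, since this value already forces $E(A,B)=\emptyset$. If $\psi>\varphi/4$, any cut with weight at least $k/3$ on each side is a valid output. Such a cut can be found greedily, as $\pi(v)\le k/2$.

Otherwise, set $\kappa=\lfloor\varphi/(4\psi)\rfloor$, $A=V$ and $B=\emptyset$. While $\pi(A)>2k/3$, apply Lemma 7.1 to $G[A]$. If it returns a good cut, move the lighter side to $B$. If it returns $Z$, move $Z$ to $B$ and stop.

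There are $O(1)$ iterations, and each moves at most half of $\pi(A)$. Each cuts $O(\sqrt{\log k}/\kappa)=O(\psi\sqrt{\log k}/\varphi)$ edges per unit of weight moved. ∎

The rest of this section proves Lemma 7.1. The edgeless case is trivial, so assume $E\ne\emptyset$. Place $\pi(v)$ *terminals* at each vertex $v$, and let $T$ be the set of all $k$ terminals. Set
$$d=\lfloor\epsilon\log k\rfloor,\qquad Q=2^d,\qquad q=4/\epsilon,\qquad\gamma=10^{-8}.$$
A *labeling* is a map $x:T\to\{0,1\}^d$ in which every coordinate takes each of its two values on at least $k/50$ terminals. Two terminals are *far* if their labels differ in at least $\gamma d$ coordinates.

### 7.1 The Distancing Player

**Lemma 7.2.** *Let $H$ be a graph on $T$ with at most $kQ$ edges. In time $k^{1+O(\epsilon)+o(1)}$, one can compute one of the following:*

**(a)** *a set $T'$ of at least $3k/4$ terminals, and edge weights $0\le D_e\le2Q^4$ of total at most $k$, such that $D(\partial_HS)\ge25\varphi|S\cap T'|$ for all $S\subseteq T$ with $|S|\le k/2$; or*

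**(b)** *a set $E'$ of at most $k/(2Q^3)$ edges, and a labeling under which far terminals are at distance greater than $q$ in $H-E'$.*

*Proof.* Let $\beta=2^{7q/\gamma}$. Start with $E'=\emptyset$ and edge weights $w_e=1$. Step $i=0,\dots,d-1$ produces one coordinate of the labeling. Before step $i$, the total weight, including that of $E'$, will be at most $W_i=2^ikQ$.

In step $i$, replace every terminal $v$ by a *cloud*, which is an expander from (F1). The cloud has $100\cdot2^iQ$ *base* vertices, and one more vertex for each unit of weighted degree of $v$ in $H-E'$. Represent each edge $e\notin E'$ by $w_e$ edges between these extra vertices, using every extra vertex once. The resulting graph has maximum degree at most 10 and has $N\in[100W_i,102W_i]$ vertices. Apply Theorem 2.3 to it.

*Suppose that an expander is returned.* Let $T'$ consist of the terminals with at least half of their base vertices in the expander. At most $10.2W_i$ vertices lie outside it, so $|T\setminus T'|\le0.204k$.

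Set $D_e=w_e/(2^iQ)$ for $e\notin E'$, and $D_e=0$ for $e\in E'$. The total is at most $k$. The update rule below keeps $w_e<2Q^5$ outside $E'$, so $D_e\le2Q^4$. Applying expansion to the clouds of $S$ gives
$$D(\partial_HS)\ge50\varphi\min\{|S\cap T'|,|T'\setminus S|\}.$$
If $|S|\le k/2$, then $|T'\setminus S|\ge k/4\ge|S\cap T'|/2$. This is outcome (a).

*Suppose that a cut is returned.* Move every cloud to the side that holds its majority. Since clouds are $c_0$-expanders, at most $p^{-1/3}N/c_0\le W_i$ vertices move. Each side retains at least $5W_i-W_i-2W_i=2W_i$ base vertices, and so at least $k/50$ terminals. This cut of $T$ is the next coordinate.

Each moved vertex adds at most one cut edge between clouds. The cut edges of $H-E'$ therefore have weight at most $2p^{-1/3}N/c_0\le W_i/\beta$, where we use $\log\beta=O(1/\epsilon)$ and that $c^*$ is large. Multiply their weights by $\beta$, which keeps the total at most $W_{i+1}$. Add to $E'$ every edge whose weight is now at least $2Q^5$.

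After $d$ steps, $|E'|\le W_d/(2Q^5)=k/(2Q^3)$. An edge outside $E'$ has weight less than $2^{6d}$, so it was cut fewer than $6d/\log\beta<\gamma d/q$ times. This is outcome (b). ∎

### 7.2 The Matching Player

Fix positive integer lengths $\ell_e\le\mathrm{poly}(k)$ on the edges of $G$, with total $\Lambda\ge k$. Let $R=\lceil\kappa\Lambda/k\rceil\le2\kappa\Lambda/k$.

**Lemma 7.3.** *Given a labeling, in time $k^{1+O(\epsilon)+o(1)}$ one can compute either a good cut, or a matching of at least $k/Q^3$ far pairs. The matching comes with an implicit routing in $G$, of congestion at most $\kappa$, by paths of $\ell$-length at most $R$. Given any weights on these paths, the resulting edge loads can be computed in time $\tilde O(k)$.*

Step 2 below is a form of the structure theorem of [ARV09]. Tracking expected maxima over growing balls and bounding their variance follows the proof in [BS16]. Dual lengths of a flow problem are also used for rounding in [AHK10, KS26].

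*Proof.* **Step 1: Flows.** Consider two labels that differ in at least $\gamma d$ coordinates, with terminal sets $T_1$ and $T_2$. Maximize $\sum_Pf_P(R-\ell(P))$ over flows on $T_1$–$T_2$ paths, with edge capacities $\kappa$ and at most one unit per terminal. This is a minimum-cost circulation problem, with a return arc of cost $-R$ that is never saturated.

By (F2), we obtain an integral optimum, of flow value $M$ say. Shortest-path potentials in its residual network give an optimal dual solution. That is, we obtain $y\ge0$ on edges and $z\ge0$ on terminals such that
$$\kappa\,y(E)+z(T)\le RM,\qquad\operatorname{dist}_{\ell+y}(a,b)+z_a+z_b\ge R\quad(a\in T_1,\ b\in T_2).$$
We do this for each of the fewer than $Q^2$ such pairs of labels.

Suppose that some flow has $M\ge k/Q^3$. By optimality, it is acyclic in $G$, and every path in any decomposition has length at most $R$. Process the vertices in topological order, keeping the flow units in lists stored as balanced search trees. At each vertex, concatenate the incoming lists, then split the result among the outgoing arcs. This gives the matching in time $\tilde O(k)$. Repeating the same operations with weights and subtree sums gives the loads.

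Otherwise, add up all the dual solutions, and keep the names $y,z$ for the sums. Then $\kappa y(E)+z(T)\le Rk/Q$. So $y(E)\le\Lambda$, and the set $T^\circ=\{a:z_a\le R/4\}$ misses at most $4k/Q\le k/100$ terminals. From now on, distances use the lengths $\ell+y$. Far terminals of $T^\circ$ are at distance at least $R/2$.

**Step 2: Two large separated sets.** Let $\xi_a=x(a)/\sqrt d$, $t^*=\lceil\sqrt d\rceil$ and $\lambda=R/(3t^*)$. For $g\in\{\pm1\}^d$, $a\in T^\circ$ and $0\le t\le t^*$, define
$$h_t(a)=\max\{\langle g,\xi_b\rangle:b\in T^\circ,\ \operatorname{dist}(a,b)\le t\lambda\},\qquad u_t(a)=h_t(a)-\langle g,\xi_a\rangle.$$
No terminal $b$ in this maximum is far from $a$. Hence $0\le u_t(a)\le\gamma\sqrt d$. Moreover, $u_t(a)$ is a maximum of linear functions of $g$ whose coefficient vectors have squared norm at most $\gamma$.

Flipping $g_i$ lowers such a maximum by at most twice the absolute value of the $i$th coefficient of the maximizer. For uniform $g$, the Efron–Stein inequality therefore gives $\operatorname{Var}_gu_t(a)\le2\gamma$.

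Choose $g$ and $a,b\in T^\circ$ uniformly and independently. By telescoping, some $t<t^*$ has $\mathbb E[h_{t+1}(b)-h_t(b)]\le\gamma$. Fix this $t$, and let $m_a=\mathbb E_gu_t(a)$.

Every coordinate takes each value on at least a $1/100$ fraction of $T^\circ$. So $\mathbb E\|\xi_a-\xi_b\|^2\ge0.0198$. As $\|\xi_a-\xi_b\|\le1$, we have $\|\xi_a-\xi_b\|\ge0.1$ with probability at least $0.0098$.

For such a pair, the Paley–Zygmund inequality gives $|\langle g,\xi_a-\xi_b\rangle|\ge0.05$ with probability at least $3/16$. The two signs are equally likely, so
$$\Pr\big[\,|\langle g,\xi_a-\xi_b\rangle+m_a-m_b|\ge0.05\,\big]\ge0.0098\cdot\tfrac3{32}>9\cdot10^{-4}.$$

By Chebyshev's inequality, each of $|u_t(a)-m_a|$ and $|u_t(b)-m_b|$ exceeds $0.02$ with probability at most $5\cdot10^{-5}$. Thus $|h_t(a)-h_t(b)|\ge0.01$ with probability at least $8\cdot10^{-4}$. Symmetry between $a$ and $b$, together with Markov's inequality, now gives
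$$\Pr[h_t(a)>h_{t+1}(b)]\ge4\cdot10^{-4}-100\gamma>3\cdot10^{-4}.$$

Fix $g$ for which this bound holds. Let $\vartheta$ be the largest value with $\Pr_a[h_t(a)\ge\vartheta]\ge1.5\cdot10^{-4}$. The event above implies that $h_t(a)>\vartheta$ or $h_{t+1}(b)<\vartheta$. Hence $\Pr_b[h_{t+1}(b)<\vartheta]\ge1.5\cdot10^{-4}$.

Let $Y=\{a\in T^\circ:\langle g,\xi_a\rangle\ge\vartheta\}$. We have shown that at least $k/10^4$ terminals are within distance $t\lambda$ of $Y$, and at least $k/10^4$ are at distance greater than $(t+1)\lambda$.

**Step 3: The cut.** The total edge length is at most $2\Lambda$. So some ball around $Y$, with radius in $[t\lambda,(t+1)\lambda]$, has at most $2\Lambda/\lambda\le6t^*k/\kappa$ boundary edges. This is a good cut.

There are only $O(Qd)$ candidates for $Y$. We run Dijkstra's algorithm from each candidate and examine all balls around it. ∎

### 7.3 The Game

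**Lemma 7.4.** *Given lengths $\ell$ as above, in time $k^{1+O(\epsilon)+o(1)}$ one can compute either a good cut, or a set $T'$ of at least $3k/4$ terminals and loads $F\in\mathbb R_{\ge0}^E$ such that:*

1. *$F_e\le4Q^8\kappa$ for every edge $e$;*
2. *$\sum_e\ell_eF_e\le2\kappa\Lambda$; and*
3. *whenever $S\subseteq V$ has $\pi(S)\le k/2$, the load $F(\partial S)$ is at least $25\varphi$ times the number of terminals of $T'$ located in $S$.*

*Proof.* Start with the empty graph $H$ on $T$. In each round, apply Lemma 7.2. On outcome (b), permanently delete $E'$ from $H$ and apply Lemma 7.3. If it finds a good cut, return the cut. Otherwise, add its matching to $H$.

The ends of a new edge were at distance greater than $q$ just before its matching was added, and deletions cannot decrease distances. So the surviving parts of the matchings satisfy (F3), and $|E(H)|\le O(qk^{1+\epsilon/2})\le kQ$ at all times.

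Every round increases $|E(H)|$ by at least $k/(2Q^3)$. Unless a good cut is found, outcome (a) therefore occurs after at most $2Q^4$ matchings.

At that point, send $D_e$ units along the path of each edge $e$ of $H$, and let $F$ be the resulting loads. Each matching contributes at most $2Q^4\kappa$ to any load, which gives property 1. The total flow is at most $k$ and its paths have length at most $R$, which gives property 2. The path of every edge of $H$ separated by $S$ crosses $\partial S$, which gives property 3. ∎

### 7.4 Completing the Proof of Lemma 7.1

We use multiplicative weights. Initially $\omega_e=k$ for all $e\in E$. There are $I=Q^8\lceil\log k\rceil$ phases. In each phase, apply Lemma 7.4 with $\ell_e=\lceil\omega_e\rceil\le2\omega_e$, and stop if it returns a good cut. Otherwise, multiply each $\omega_e$ by $1+F_e/(4Q^8\kappa)$.

By property 2, a phase multiplies $\omega(E)$ by at most $1+Q^{-8}$. So $\omega(E)\le2k^2\exp(\lceil\log k\rceil)\le k^4$ throughout, and the lengths stay polynomially bounded.

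Let $\bar F$ be the average load over all phases. By property 1 and the inequality $1+x\ge2^x$ on $[0,1]$,
$$2^{I\bar F_e/(4Q^8\kappa)}\le\omega_e\le k^4,\qquad\text{so}\qquad\bar F_e\le16\kappa.$$

Let $\mu(v)$ be the average, over the phases, of the number of terminals of $T'$ at $v$. Then $0\le\mu\le\pi$ and $\mu(V)\ge3k/4$. By property 3, every $S$ with $\pi(S)\le k/2$ satisfies
$$16\kappa|\partial S|\ge\bar F(\partial S)\ge25\varphi\,\mu(S).$$
Lemma 3.2 with $\psi=\varphi/\kappa$ now gives the required set $Z$. Since $I\le k^{O(\epsilon)}$, the total running time is $k^{1+O(\epsilon)+o(1)}$. ∎

## 8. Applications – Proof of Theorem 2.5

### 8.1 Sparsest Cut and Lowest Conductance Cut

We may assume that $G$ is connected. Use $\pi\equiv\lceil m/n\rceil$ for Sparsest Cut, and $\pi=\deg$ for Lowest Conductance Cut. In both cases $m\le k=O(m)$.

Run Theorem 2.4 for $\psi=2^ik^{-2}$, with $i=0,1,\dots$, until $\psi>m$. The first run has $B=\emptyset$, and the last has $B\ne\emptyset$. So for some $\psi$, the set $B$ is empty at $\psi$ and nonempty at $2\psi$.

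The run at $\psi$ certifies that $G$ is a $(\psi,\pi)$-expander. The run at $2\psi$ gives a cut with at most $2\Gamma\psi\pi(B)\le4\Gamma\psi\min\{\pi(A),\pi(B)\}$ edges. This is a $4\Gamma$-approximation.

### 8.2 Minimum Balanced Cut

Ignore isolated vertices, take $\pi=\deg$, and try the same values of $\psi$. If the first run has $\pi(B)\ge k/4$, its cut has no edges and we are done. The last run has $\pi(B)\ge k/3$.

Otherwise, then, for some $\psi$ we have $\pi(B)<k/4$ at $\psi$ and $\pi(B)\ge k/4$ at $2\psi$. An optimal balanced cut splits the expander $G[A]$ of the former run into parts of weight at least $k/12$. Hence $\mathrm{OPT}\ge\psi k/12$. The cut of the latter run has at most $2\Gamma\psi k\le24\Gamma\cdot\mathrm{OPT}$ edges.

### 8.3 Expander Decomposition

Apply Theorem 2.4 with $\pi$ equal to the degrees in the current subgraph, after making isolated vertices into singleton parts. If $\pi(B)\ge k/3$, recurse on both sides. Otherwise, output $A$ and recurse on $B$.

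Every output part has conductance at least $\psi$. The recursion has $O(\log m)$ levels, each of which cuts $O(\Gamma\psi m)$ edges. So $\psi=\Theta(\delta/(\Gamma\log m))$ suffices.

A subgraph may have volume below the threshold $k_0=2^{2^{O(1/\epsilon^3)}}$ that Theorem 2.4 requires. In that case, multiply $\pi$ by an integer to reach total weight $\Theta(k_0)$, and divide $\psi$ by the same integer. Such a call costs $\mathrm{poly}(k_0)\le m^{O(\epsilon)}$, because $n$ is large, and there are $O(n)$ calls. The total time is $m^{1+O(\epsilon)+o(1)}$, independently of $\delta$. ∎

## References

- [AHK10] S. Arora, E. Hazan, S. Kale. $O(\sqrt{\log n})$ approximation to Sparsest Cut in $\tilde O(n^2)$ time. *SIAM J. Comput.*, 2010.
- [ARV09] S. Arora, S. Rao, U. Vazirani. Expander flows, geometric embeddings and graph partitioning. *J. ACM*, 2009.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023; arXiv:2309.16629.
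- [BHHT25] G. Bodwin, B. Haeupler, D E. Hershkowitz, Z. Tan. Simple length-constrained expander decompositions. arXiv:2510.10227.
- [BKW03] A. Blum, A. Kalai, H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. *J. ACM*, 2003.
- [BS16] B. Barak, D. Steurer. Proofs, beliefs, and algorithms through the lens of sum-of-squares. Lecture notes, 2016.
- [CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020; arXiv:1910.08025.
- [CGP+18] T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, J. Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. FOCS 2018.
- [Chu23] J. Chuzhoy. A distanced matching game, decremental APSP in expanders, and faster deterministic algorithms for graph cut problems. SODA 2023.
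- [CKPS23] L. Chen, R. Kyng, M. Probst Gutenberg, S. Sachdeva. A simple framework for finding balanced sparse cuts via APSP. arXiv:2209.08845.
- [FS97] Y. Freund, R. Schapire. A decision-theoretic generalization of on-line learning and an application to boosting. *JCSS*, 1997.
- [HHL+24] B. Haeupler, D E. Hershkowitz, J. Li, A. Roeyskoe, T. Saranurak. Low-step multi-commodity flow emulators. arXiv:2406.14384.
- [HHT23] B. Haeupler, D E. Hershkowitz, Z. Tan. Parallel greedy spanners. Preprint, 2023.
- [HJS25] B. Haeupler, Y. Jiang, T. Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. arXiv:2511.08551.
- [HLS24] B. Haeupler, Y. Long, T. Saranurak. Dynamic deterministic constant-approximate distance oracles with $n^\epsilon$ worst-case update time. arXiv:2402.18541.
- [KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM*, 2009.
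- [KS26] V. Kolmogorov, J. Spalding-Jamieson. Fast approximation algorithms for balanced edge and vertex separators. arXiv:2603.15782.
- [LR99] T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM*, 1999.
- [LV26] J. Li, T. Vaughn. Deterministic spectral sparsification in almost-linear time for dense graphs. arXiv:2608.13910.
- [RV05] E. Rozenman, S. Vadhan. Derandomized squaring of graphs. RANDOM 2005.
- [She09] J. Sherman. Breaking the multicommodity flow barrier for $O(\sqrt{\log n})$-approximations to sparsest cut. FOCS 2009; arXiv:0908.1379.
- [Spe77] J. Spencer. Balancing games. *J. Combin. Theory B*, 1977.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
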